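\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Approximation by Lakes of Wada in Projective Space]{Approximation by Attracting Basins and\\ Lakes of Wada in Projective Space}
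\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose $\PP^k$, $k\geq2$, is partitioned into $d\geq2$ open sets and their common boundary $J$. We show that this partition can be approximated by the attracting basins and the Julia set of a holomorphic endomorphism if and only if $J$ is a Hausdorff limit of algebraic hypersurfaces. The endomorphism can be chosen hyperbolic, with exactly $d$ Fatou components, each completely invariant and each having the whole Julia set as its boundary. For $d\geq3$ these components are Lakes of Wada. The small Julia set, the Green current and the equilibrium measure can be approximately prescribed at the same time, subject only to the obvious inclusions between supports.
\end{abstract}

\maketitle

\section{Introduction}

In several complex variables, the role of rational maps is played by the \emph{endomorphisms}
\begin{equation}
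f=[F_0:\dots:F_k]:\PP^k\rightarrow\PP^k
\end{equation}
of complex projective space. Here $F_0,\dots,F_k$ are \emph{forms} (homogeneous polynomials) of the same degree $D\geq2$ with no common zero in $\PP^k$. The \emph{Fatou set} $\cF(f)$ is the largest open set on which the iterates $f^n$ are normal, and the \emph{Julia set} $\cJ(f)$ is its complement. We call $f$ \emph{hyperbolic} if, along every bi-infinite orbit in its chain recurrent set, the tangent spaces split invariantly into a uniformly expanded and a uniformly contracted subspace. This implies Axiom A.

Three further objects are attached to $f$; see \cite{DS} for the facts in this paragraph. Writing $F=(F_0,\dots,F_k)$, the function $\lim D^{-n}\log\|F^n\|$ is the potential of a positive closed $(1,1)$-current $T_f$ of mass one, the \emph{Green current}. By a theorem of Forn\ae ss--Sibony and Ueda, $\supp T_f=\cJ(f)$. The \emph{equilibrium measure} $\mu_f=T_f^k$ is the limit of $D^{-kn}(f^n)^*\nu$ for any smooth probability measure $\nu$. Its support $\cJ_k(f)\subset\cJ(f)$ is the \emph{small Julia set}.

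For $k=1$, Fisher, Hill, Lazebnik and Thompson \cite{FHLT} proved that every partition of the sphere into $d$ open sets and their common boundary can be approximated by the $d$ attracting basins and the Julia set of a hyperbolic map. The best known such partitions are the \emph{Lakes of Wada}, in which $d\geq3$ and the open sets are connected. The approximating basins cannot share this feature, because a rational map has at most two completely invariant Fatou components. Indeed, it is not known whether a rational map with more than two Fatou components can have two components with the same boundary. This question goes back to Fatou \cite{Fa}; see \cite{MRW}. We study both issues in higher dimensions.

\begin{question}\label{quest}
Let $k\geq2$. Which partitions of $\PP^k$ into open sets $A_1,\dots,A_d$ and their common boundary can be approximated by the attracting basins and the Julia set of an endomorphism? Can the endomorphism be hyperbolic, with no other Fatou components? Can its basins be connected?
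\end{question}

\begin{notation}
Distances in $\PP^k$ refer to the Fubini--Study metric. We write $N_\varepsilon(A)$ for the open $\varepsilon$-neighborhood of $A$, and $d_H$ for the Hausdorff distance. Sets converge in the Hausdorff sense, and currents and measures converge weakly. We say that $f$ is a \emph{Wada map with lakes $\cA_1,\dots,\cA_d$} if $f$ is hyperbolic, the $\cA_j$ are precisely the connected components of $\cF(f)$, each $\cA_j$ is the full basin of an attracting fixed point, and
\[ \partial\cA_1=\dots=\partial\cA_d=\cJ(f). \]
\end{notation}

\noindent The following theorem answers all three parts of Question \ref{quest}.

\begin{thmx}\label{thmA}
Let $k,d\geq2$, and let $\PP^k=A_1\sqcup\dots\sqcup A_d\sqcup J$, where the $A_j$ are nonempty open sets with common boundary $J$. The following are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $J$ is a limit of algebraic hypersurfaces.
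\item $J$ is a limit of Julia sets of endomorphisms of $\PP^k$.
\item For every $\varepsilon>0$ there is a Wada map $f$ with lakes $\cA_1,\dots,\cA_d$ so that $d_H(J,\cJ(f))<\varepsilon$ and $d_H(A_j,\cA_j)<\varepsilon$ for each $j$.
\end{enumerate}
\end{thmx}

For $k=1$ a hypersurface is a finite set, so condition (1) always holds. For $k\geq2$ it is a real restriction, and it does not follow from pseudoconvexity of the $A_j$ (Remark \ref{wermer}). We will deduce Theorem \ref{thmA} from a more precise statement.

\begin{thmx}\label{thmB}
Let $k,d\geq2$. Let the compact set $J\subset\PP^k$ be a limit of algebraic hypersurfaces, and write $\PP^k\setminus J=A_1\sqcup\dots\sqcup A_d$ with each $A_j$ open (possibly empty). Let $S\subset J$ be closed, let $\mu$ be a probability measure supported in $S$, and let $T$ be a positive closed $(1,1)$-current of mass one supported in $J$. Then there are Wada maps $f_n$ with lakes $\cA_1^n,\dots,\cA_d^n$ so that
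\[ \cJ(f_n)\rightarrow J,\qquad \cJ_k(f_n)\rightarrow S,\qquad T_{f_n}\rightarrow T,\qquad \mu_{f_n}\rightarrow\mu, \]
and so that each compact subset of $A_j$ lies in $\cA_j^n$ for all large $n$.
\end{thmx}

The hypotheses on $(J,S,T,\mu)$ are also necessary (Remark \ref{guedj}), so Theorem \ref{thmB} describes all limits of quadruples $(\cJ(f),\cJ_k(f),T_f,\mu_f)$. In particular, the quadruple of an \emph{arbitrary} endomorphism is a limit of quadruples of hyperbolic ones, although hyperbolicity is not dense among endomorphisms of a fixed degree \cite{Bu}, \cite{Du}. The degrees in Theorems \ref{thmA} and \ref{thmB} are large, but Lakes of Wada already occur for quadratic maps.

\begin{thmx}\label{thmC}
For all $k,D,d\geq2$ there is a hyperbolic endomorphism $f$ of $\PP^k$ of degree $D$ with exactly $d$ Fatou components, each of which has boundary $\cJ(f)$.
\end{thmx}

\noindent By contrast, a rational map has $0$, $1$, $2$ or infinitely many Fatou components.

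Let us place these results in the literature. Approximation of planar sets by Julia sets was studied by Lindsey \cite{Li}, and then in \cite{BP}, \cite{Ca}, \cite{BKS}, \cite{LY}, \cite{BEL}. The closest result to Theorem \ref{thmA} is that of \cite{FHLT}. We borrow from it the device of post-composing with a high iterate of a map whose critical points are all fixed; a related device appears in \cite{DKM}. The approximation of positive closed currents by divisors, with control of the supports, is due to Duval and Sibony \cite{DuS} and Guedj \cite{Gu}. The implication $(2)\Rightarrow(1)$ in Theorem \ref{thmA} is a direct consequence of their work.

Fatou components with a common boundary are known in noncompact settings. The attracting basins of a complex H\'enon map all have the same boundary \cite{BS}, and wandering domains of entire functions can form Lakes of Wada \cite{MRW}. The idea of obtaining maps in several variables by perturbing a map whose image is a curve was used in \cite{HO}, where it produces Lakes of Wada for H\'enon maps, and in \cite{FS} for endomorphisms of $\PP^2$.

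Our contribution is the sufficiency of condition (1), together with control of the entire Fatou set. What makes $k\geq2$ different is that a generic fiber of a rational function on $\PP^k$ is connected. Such a fiber joins up the components into which a one-dimensional basin is broken. This mechanism is absent when $k=1$, and we do not answer Fatou's question for rational maps. Nor do we prescribe the intermediate Julia sets $\supp T_f^i$, $1<i<k$, which appear when $k\geq3$.

The proof runs as follows. Given forms $R_0,\dots,R_k$, we consider the map
\[ f_t=[R_0:R_1:tR_2:\dots:t^{k-1}R_k] \]
for small $t>0$. Away from $\{R_0=R_1=0\}$, it is close to the map $\rho=[R_0:R_1:0:\dots:0]$, which collapses $\PP^k$ onto a line. Suppose that the forms are generic and that $\rho$ is hyperbolic on this line. Then every orbit descends a flag of linear subspaces until it is caught by an attracting cycle or by one of $k$ hyperbolic sets, whose expanding directions lead into every basin. The fibers of $\rho$ make the basins connected. This is carried out in Section \ref{sec_C}. In Section \ref{sec_AB} we choose the forms. The Oka--Weil theorem makes $\rho$ nearly constant on most of each $A_j$, an approximate common factor of $R_0$ and $R_1$ dictates the Green current, and Jacobi inversion on a curve lets us position the common zeros of $R_0,\dots,R_{k-1}$, near which the small Julia set lies.

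\section{Proof of Theorem \ref{thmC}.}\label{sec_C}

\begin{notation}\label{setup}
Let $k\geq2$, and let $R=(R_0,\dots,R_k)$ be forms of degree $D\geq2$ in $Z_0,\dots,Z_k$. We set
\begin{align*}
H_i&:=\{Z_{i+1}=\dots=Z_k=0\} &&(1\leq i\leq k),\\
B_i&:=\{R_0=\dots=R_{i-1}=0\} &&(2\leq i\leq k+1).
\end{align*}
Thus $H_k=\PP^k$. We identify the line $H_1$ with $\Chat$ by the coordinate $Z_0/Z_1$, and define
\[ \rho:=[R_0:R_1:0:\dots:0]:\PP^k\setminus B_2\rightarrow H_1. \]
We call $R$ \emph{admissible} if:
\begin{enumerate}[label=(\alph*)]
\item $B_{i+1}\cap H_i=\emptyset$ for $1\leq i\leq k$;
\item for $2\leq i\leq k$, the set $X_i:=B_i\cap H_i$ consists of $D^i$ simple common zeros of the restrictions of $R_0,\dots,R_{i-1}$ to $H_i$;
\item $R_0$ is irreducible;
\item the rational map $r:=\rho|_{H_1}$ is hyperbolic, that is, each of its critical points is attracted to an attracting cycle.
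\end{enumerate}
For admissible $R$ and $t>0$, condition (a) shows that $r$ has degree $D$ and that
\begin{equation}
f_t:=[R_0:R_1:tR_2:t^2R_3:\dots:t^{k-1}R_k]
\end{equation}
is an endomorphism of $\PP^k$.
\end{notation}

\begin{rem}\label{generic}
Each of (a), (b), (c) holds on a nonempty Zariski open set of tuples $R$. For (c) this uses $k\geq2$. Condition (d) is stable under small perturbations. So are the number and periods of the attracting cycles of $r$, and the inclusion of a given compact set in one of their basins.
\end{rem}

\noindent We fix an admissible $R$.

\begin{lem}\label{collapse}
Let $1\leq i\leq k$, and let $E\subset\PP^k\setminus B_{i+1}$ be compact. Then $\dist(f_t(x),H_i)=O(t)$ uniformly for $x\in E$. If $i=1$, then $f_t\rightarrow\rho$ uniformly on $E$ as $t\rightarrow0$.
\end{lem}

\begin{proof}
Represent points of $E$ by unit vectors. One of the first $i+1$ coordinates of $f_t$ is then bounded below in modulus by a constant multiple of $t^{i-1}$, while the remaining coordinates are $O(t^i)$.
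\end{proof}

\begin{notation}\label{sinks}
Let $\cZ$ be the set of attracting periodic points of $r$, and let $\tau$ be a common period. Since $H_1\cap B_2=\emptyset$, the map $\rho$ can be iterated. At $\zeta\in\cZ$, the derivative of $\rho^\tau$ has eigenvalues $(r^\tau)'(\zeta),0,\dots,0$. So $\zeta$ is an attracting fixed point of $\rho^\tau$, and we denote its basin by $\cB_\zeta\subset\PP^k\setminus B_2$.

Choose a small ball $W_\zeta$ about $\zeta$, in suitable local coordinates, on whose closure $\rho^\tau$ is a strict contraction into $W_\zeta$. For small $t$, the map $f_t^\tau$ has an attracting fixed point near $\zeta$ which attracts all of $W_\zeta$. We denote its full basin under $f_t^\tau$ by $\cA_\zeta$. The map $f_t$ permutes these fixed points as $r$ permutes $\cZ$, so
\begin{equation}\label{permute}
f_t^{-1}(\cA_{r(\zeta)})=\cA_\zeta.
\end{equation}
Some iterate of $\rho^\tau$ maps any given compact subset of $\cB_\zeta$ into $W_\zeta$. Hence, by Lemma \ref{collapse},
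\begin{equation}\label{exhaust}
\text{each compact subset of $\cB_\zeta$ lies in $\cA_\zeta$ for all small $t$.}
\end{equation}
\end{notation}

\begin{lem}\label{connected}
For all small $t$, each $\cA_\zeta$ is connected.
\end{lem}

\begin{proof}
Let $\Omega_\zeta$ be the component of $\cA_\zeta$ containing $W_\zeta$. Irreducibility is a Zariski open condition, so by (c) all but finitely many members of the pencil spanned by $R_0$ and $R_1$ are irreducible. An irreducible hypersurface remains path connected when a proper subvariety is removed. We may therefore choose $b\in W_\zeta\cap H_1$ so that $\rho^{-1}(b)$ is path connected. The finite set
\[ f_t^{-1}(b)=\rho^{-1}(b)\cap\{R_2=\dots=R_k=0\} \]
does not depend on $t$. Choose a compact connected set $E\subset\rho^{-1}(b)$ containing it. By Lemma \ref{collapse}, $f_t(E)\subset W_\zeta\subset\Omega_\zeta$ for small $t$.

Since $f_t$ is open and proper, every component of $f_t^{-1}(\Omega_\zeta)$ maps onto $\Omega_\zeta$, and so meets $E$. Thus $f_t^{-1}(\Omega_\zeta)$ is connected. This holds for every $\zeta\in\cZ$, so (\ref{permute}) gives $f_t^{-1}(\Omega_{r(\zeta)})=\Omega_\zeta$. Consequently $f_t^{-\tau}(\Omega_\zeta)=\Omega_\zeta$, and
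\[ \cA_\zeta=\bigcup_{n\geq0}f_t^{-n\tau}(\Omega_\zeta)=\Omega_\zeta. \qedhere \]
\end{proof}

\noindent We turn to the orbits which avoid the sets $\cA_\zeta$.

\begin{notation}\label{charts}
Set $X_1:=\cJ(r)$. Conjugating by a linear change of $(Z_0,Z_1)$ preserves the form of $f_t$, so we may assume $\infty\notin X_1$. For each $1\leq i\leq k$, neither $Z_i$ nor $R_i$ vanishes on $X_i$. This follows from (a) if $i\geq2$, and from the invariance of $\cJ(r)$ if $i=1$.

Near $X_i$ we use the chart $Z_i=1$, with coordinates $u=(Z_0,\dots,Z_{i-1})$ and $v=(Z_{i+1},\dots,Z_k)$, so that $H_i=\{v=0\}$. There is no $v$ when $i=k$. In a fixed neighborhood of $X_i$,
\begin{equation}\label{normalform}
f_t(u,v)=\big(\Lambda_t\,a(u,v),\,O(t)\big),\qquad a:=(R_0/R_i,\dots,R_{i-1}/R_i),
\end{equation}
where the estimate $O(t)$ also holds for first derivatives. If $i\geq2$, then $\Lambda_t$ is a diagonal matrix with $\|\Lambda_t^{-1}\|\leq t$, and $\partial a/\partial u$ is invertible on $X_i$ by (b). If $i=1$, then $\Lambda_t=1$ and $a(u,0)=r(u)$.

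In these charts we use Euclidean lengths, with one exception. When $i=1$, lengths in the variable $u$ refer to a smooth conformal metric near $\cJ(r)$ which $r$ strictly expands \cite[Theorem 19.1]{Mi}.

Call a tangent vector $(\dot u,\dot v)$ \emph{horizontal} if $|\dot v|\leq\gamma|\dot u|$. For a sufficiently small $\gamma>0$, there are constants $c>0$, $\lambda>1$ and neighborhoods $U_i'$ of $X_i$ on which (\ref{normalform}) holds and all horizontal vectors satisfy
\begin{equation}\label{expand}
|da(\dot u,\dot v)|\geq\lambda|\dot u|\ \text{ if } i=1,\qquad |da(\dot u,\dot v)|\geq c|\dot u|\ \text{ if } i\geq2.
\end{equation}
A \emph{horizontal graph of radius $\eta$ centered at $x$} is the graph $v=\sigma(u)$ of a holomorphic map on the ball of radius $\eta$ about $u(x)$, which passes through $x$ and has only horizontal tangent vectors. We fix a small $\eta_0>0$ and $0<\delta<\eta_0/2$, and put
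\[ U_i:=\{(u,v):\dist(u,X_i)<\delta,\ |v|<\delta\}. \]
Here $\eta_0$ is so small that every horizontal graph of radius at most $\eta_0$ centered in $U_i$ lies in $U_i'$. For $i=1$ we also require $\lambda\eta_0$ to be less than the injectivity radius of the metric near $X_1$. None of these choices depends on $t$.
\end{notation}

\begin{lem}\label{graphs}
The following hold for all small $t$ and $1\leq i\leq k$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The bi-infinite orbits contained in $U_i$ are uniformly hyperbolic.
\item Let $\Gamma$ be a horizontal graph of radius $\eta\leq\eta_0$ centered at $x\in U_i$. If $i=1$, assume also that $f_t(x)\in U_1$. Then $f_t(\Gamma)$ contains a horizontal graph centered at $f_t(x)$ on which $|v|=O(t)$. Its radius is $\lambda\eta$ if $i=1$, and $c\eta/t$ if $i\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\lambda_1:=\lambda$, and $\lambda_i:=c/t$ for $i\geq2$. By (\ref{normalform}) and (\ref{expand}), the derivative of $f_t$ on $U_i'$ multiplies the length of the $u$-component of a horizontal vector by at least $\lambda_i$. It maps the horizontal cone into a cone $|\dot v|\leq O(t)|\dot u|$. Moreover, if the image $(\dot u',\dot v')$ of a vector $w$ is not horizontal, then its length is at most $(1+1/\gamma)|\dot v'|=O(t)|w|$. The cone criterion for hyperbolicity now gives (i).

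For (ii), consider the map sending $u$ to the first component of $f_t(u,\sigma(u))$. It is a local biholomorphism on a ball of radius $\eta$, and it expands every tangent vector by at least $\lambda_i$. Lifting radial geodesics gives an inverse branch on the ball of radius $\lambda_i\eta$ about $u(f_t(x))$. The corresponding part of $f_t(\Gamma)$ is a graph. It is horizontal by the first paragraph, and $|v|=O(t)$ on it by (\ref{normalform}).
\end{proof}

\begin{lem}\label{filtration}
For all small $t$, every forward orbit of $f_t$ either lies in $\bigcup_\zeta\cA_\zeta$, or eventually stays in a single $U_i$. Moreover, $f_t$ is hyperbolic.
\end{lem}

\begin{proof}
By (a), we may choose open neighborhoods $\cN_i$ of $H_i$ so thin that
\[ \overline{\cN_i}\cap B_{i+1}=\emptyset\quad(i\geq1),\qquad \overline{\cN_i}\cap B_i\subset U_i\quad(i\geq2). \]
In particular $\cN_k=\PP^k$. Since $r$ is hyperbolic, the compact set $H_1\setminus U_1$ lies in $\bigcup_\zeta\cB_\zeta$. So we may also require $\overline{\cN_1}\setminus U_1\subset\bigcup_\zeta\cB_\zeta$. By Lemma \ref{collapse} and (\ref{exhaust}), for small $t$ we have
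\begin{equation}\label{trap}
f_t(\overline{\cN_i})\subset\cN_i,\qquad f_t(\overline{\cN_i}\setminus U_i)\subset\cN_{i-1}\ \ (i\geq2),\qquad \overline{\cN_1}\setminus U_1\subset\bigcup_\zeta\cA_\zeta.
\end{equation}
Given an orbit outside $\bigcup_\zeta\cA_\zeta$, let $i$ be the least index for which it enters $\cN_i$. By (\ref{trap}), it stays in $\cN_i\cap U_i$ from then on.

Now suppose that $x$ is chain recurrent and $f_t^n(x)\in\cN_i$. A sufficiently fine periodic pseudo-orbit through $x$ enters $\cN_i$, and by the first inclusion in (\ref{trap}) it cannot leave. Hence $x\in\cN_i$. The only chain recurrent points in the basin of an attracting cycle are the points of the cycle. It follows that a bi-infinite orbit in the chain recurrent set is either one of the attracting cycles, or is contained in a single $U_i$. Lemma \ref{graphs}(i) finishes the proof.
\end{proof}

\begin{prop}\label{wada}
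For all small $t$, the map $f_t$ is hyperbolic, its Fatou components are exactly the sets $\cA_\zeta$, $\zeta\in\cZ$, and $\partial\cA_\zeta=\cJ(f_t)$ for each $\zeta$.
\end{prop}

\begin{proof}
An attracting basin lies in the Fatou set, and its boundary lies in the Julia set. So by Lemmas \ref{connected} and \ref{filtration}, it suffices to prove that every neighborhood $O$ of a point $x\notin\bigcup_\zeta\cA_\zeta$ meets all of the $\cA_\zeta$. By (\ref{permute}), we need only find one forward image of $O$ which meets all of them. The conditions on $t$ below will not depend on $x$ or $O$.

Since $f_t$ is open, Lemma \ref{filtration} lets us assume that the orbit of $x$ stays in $U_i$. The set $O$ contains a small horizontal graph centered at $x$. Applying Lemma \ref{graphs}(ii) repeatedly, we find that some $f_t^n(O)$ contains a horizontal graph $\Gamma$ of radius $\eta_0$, centered at $f_t^n(x)$, on which $|v|=O(t)$.

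Suppose $i\geq2$. Then $f_t(\Gamma)$ contains a graph of radius $c\eta_0/t$, centered in the bounded set $U_i$, on which $|v|=O(t)$. Each $W_\zeta$ is an open set meeting $H_i$, so it contains a point $(u_\zeta,0)$ of the chart $Z_i=1$. Therefore $f_t(\Gamma)$ meets every $W_\zeta$ when $t$ is small.

Suppose $i=1$. As $\delta<\eta_0/2$, the projection of $\Gamma$ to $H_1$ contains a disc of radius $\eta_0/2$ centered on $\cJ(r)$. Now $\cJ(r)$ is the boundary in $H_1$ of each basin $\cB_\zeta\cap H_1$ of $r^\tau$. So there is a finite set $Y_\zeta\subset\cB_\zeta\cap H_1$ which meets every such disc. By (\ref{exhaust}), a fixed neighborhood of $Y_\zeta$ in $\PP^k$ lies in $\cA_\zeta$ for all small $t$. Therefore $\Gamma$ meets every $\cA_\zeta$ when $t$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose $\alpha\in\C$ so that $0$ has exact period $d-1$ under $u\mapsto u^D+\alpha$. This polynomial is hyperbolic and has $d$ attracting periodic points, including $\infty$. By Remark \ref{generic}, the tuple $(Z_0^D+\alpha Z_1^D,Z_1^D,\dots,Z_k^D)$ has an admissible perturbation with $\#\cZ=d$. Now apply Proposition \ref{wada}.
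\end{proof}

\begin{rem}
The tuple $(Z_0^2-Z_1^2-Z_2^2,\ Z_1^2-Z_2^2,\ Z_2^2)$ is admissible, with $r(u)=u^2-1$ and $X_2=\{[\pm\sqrt2:\pm1:1]\}$. So for small $t>0$, the extension to $\PP^2$ of
\[ (z,w)\mapsto t^{-1}\big(z^2-w^2-1,\ w^2-1\big) \]
has exactly three Fatou components, and they are Lakes of Wada.
\end{rem}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}.}\label{sec_AB}

\begin{notation}
For a nonzero form $q$ of positive degree, $\langle q\rangle$ denotes the current of integration over the divisor of $q$, divided by $\deg q$. It has mass one, and depends continuously on $q$ among forms of a given degree.
\end{notation}

\begin{rem}\label{guedj}
We will use the following theorem of Guedj \cite{Gu}, which builds on \cite{DuS}: \emph{for every positive closed $(1,1)$-current $T$ of mass one on $\PP^k$, there are forms $q_n$ with $\langle q_n\rangle\rightarrow T$ and $\{q_n=0\}\rightarrow\supp T$.}

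Applied to $T_f$, it shows that every Julia set is a limit of algebraic hypersurfaces. The same then holds for every limit of Julia sets, which proves $(2)\Rightarrow(1)$ in Theorem \ref{thmA}. The inclusions $\supp T_f\subset\cJ(f)$ and $\supp\mu_f\subset\cJ_k(f)\subset\cJ(f)$ pass to limits. So all the hypotheses on $(J,S,T,\mu)$ in Theorem \ref{thmB} are necessary.
\end{rem}

\noindent We first locate the objects of Theorem \ref{thmB} for the maps of Section \ref{sec_C}.

\begin{prop}\label{limits}
Let $R$ be admissible. As $t\rightarrow0$, we have $\cJ_k(f_t)\rightarrow X_k$, the measures $\mu_{f_t}$ converge to the uniform probability measure on $X_k$, and
\begin{equation}\label{greenlimit}
T_{f_t}\rightarrow\int_{H_1}\langle b_1R_0-b_0R_1\rangle\,d\mu_r([b_0:b_1]).
\end{equation}
\end{prop}

\begin{proof}
The number $\delta$ in Notation \ref{charts} may be taken arbitrarily small. Then $U_k$ consists of $D^k$ balls with disjoint closures in $\C^k=\PP^k\setminus H_{k-1}$, centered at the points of $X_k=B_k$. The map $f_t$ sends each center to $0\in\C^k$. By Lemma \ref{graphs}(ii), for small $t$ there is a branch of $f_t^{-1}$ mapping $U_k$ into each of these balls. Since $f_t$ has topological degree $D^k$, there are no other branches. So if $\nu$ is a smooth probability measure supported in $U_k$ and $n\geq1$, then $D^{-kn}(f_t^n)^*\nu$ gives mass $D^{-k}$ to each ball. Hence $\mu_{f_t}$ gives mass $D^{-k}$ to the closure of each ball. This proves the first two assertions.

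For $t\geq0$, put $F_t:=(R_0,R_1,tR_2,\dots,t^{k-1}R_k)$ and $h_t([Z]):=\log(\|F_t(Z)\|/\|Z\|^D)$, and let $f_0:=\rho$. Then
\[ G_t(Z):=\lim_{n\rightarrow\infty}D^{-n}\log\|F_t^n(Z)\|=\log\|Z\|+\sum_{n\geq0}D^{-n-1}h_t\big(f_t^n([Z])\big). \]
Let $E\subset\PP^k\setminus B_2$ be compact. For small $t\geq0$, the orbits starting in $E$ stay in $E\cup\overline{\cN_1}$, where $h_t$ is bounded uniformly in $t$. Hence $G_t\rightarrow G_0$ pointwise over $\PP^k\setminus B_2$. The $G_t$ are plurisubharmonic and locally uniformly bounded above, so the convergence holds in $L^1_{\mathrm{loc}}(\C^{k+1})$.

Finally, $G_0=D^{-1}G_r(R_0,R_1)$, where $G_r$ is the corresponding function for $r$ on $\C^2$. With $(b_0,b_1)$ a unit vector,
\[ G_r(Z_0,Z_1)=\int\log|b_1Z_0-b_0Z_1|\,d\mu_r([b_0:b_1])+\text{const}. \]
The Poincar\'e--Lelong formula now gives (\ref{greenlimit}).
\end{proof}

\begin{notation}\label{data}
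Let $J,A_1,\dots,A_d,S,T,\mu$ be as in Theorem \ref{thmB}. Fix $\varepsilon>0$, and define the compact sets
\[ L_j:=\{x\in A_j:\dist(x,J)\geq\varepsilon\},\qquad L:=L_1\cup\dots\cup L_d. \]
Fix open neighborhoods $\cM$ of $\mu$ among probability measures, and $\cT$ of $T$ among positive closed $(1,1)$-currents of mass one. We take $\cT$ to be defined by finitely many strict linear inequalities, so that any average of members of $\cT$ belongs to $\cT$.

Choose distinct points $s_1,\dots,s_l\in S$ whose $\varepsilon$-neighborhoods cover $S$, and positive weights $\theta_i$ with $\sum\theta_i\delta_{s_i}\in\cM$. Then choose disjoint open balls $O_i$ about $s_i$, of radius less than $\varepsilon$, and $0<\kappa<\min\theta_i$. We take these so small that $\cM$ contains every probability measure $\nu$ carried by $\bigcup O_i$ with $|\nu(O_i)-\theta_i|<\kappa$ for all $i$. A finite set with multiplicities is \emph{well placed} if its normalized counting measure is such a $\nu$. Its Hausdorff distance from $S$ is then less than $2\varepsilon$.
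\end{notation}

\begin{notation}
As in \cite{FHLT}, we use the polynomial $z^d+\frac{d}{d-1}z$. It has $d$ distinct critical points in $\Chat$, and it fixes each of them. Let $P$ be a M\"obius conjugate of it whose critical points $w_1,\dots,w_d$ are finite and for which $\infty\in\cF(P)$. The map $P$ is hyperbolic, so $\cF(P)$ is the union of the basins of the $w_j$, and $\cJ(P)$ is nowhere dense. Let $\Delta_j\subset\C$ be an open disc centered at $w_j$ whose closure lies in the basin of $w_j$.
\end{notation}

\begin{lem}\label{runge}
There are homogeneous coordinates on $\PP^k$, and linearly independent forms $p,q$ of the same degree, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The divisor of $q$ is a smooth hypersurface $V$ which meets each $O_i$. Moreover, $J\subset N_\varepsilon(V)$ and $\langle q\rangle\in\cT$.
\item The function $p/q$ is holomorphic near $L_j\cup\{\xi_j\}$ and maps this set into $\Delta_j$, where $\xi_j:=[w_j:1:0:\dots:0]$.
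\end{enumerate}
\end{lem}

\begin{proof}
Let $x\in J$. Take a hypersurface very close to $J$, and move it by a unitary map close to the identity so that it passes through $x$. This gives a form $q_x$ which vanishes at $x$ and has no zero on $L$. Choose a form $q_x'$ of the same degree with $q_x'(x)\neq0$. On a neighborhood of $x$, the function $|q_x'/q_x|$ exceeds all of its values on $L$. Cover $J$ by finitely many of these neighborhoods, and let $q_1$ be the product of the corresponding $q_x$. By including further factors $q_x$, we arrange that $q_1$ vanishes at each $s_i$ and that $J\subset N_\varepsilon(\{q_1=0\})$.

The variety $Y:=\PP^k\setminus\{q_1=0\}$ is affine, so it embeds as a closed subvariety of some $\C^N$. Let $\widehat L\subset Y$ be the polynomial hull of $L$. The chosen functions $q_x'/q_x$ are regular on $Y$, so $\widehat L\cap J=\emptyset$. Thus $\widehat L$ is the disjoint union of the compact sets $\widehat L\cap A_j$.

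The open set $Y\setminus\widehat L$ is nonempty. It therefore contains $d$ collinear points projectively equivalent to $w_1,\dots,w_d$, and we choose coordinates in which these points are $\xi_1,\dots,\xi_d$. Adding finitely many points preserves polynomial convexity. So the Oka--Weil theorem applies to the locally constant function equal to $w_j$ near $(\widehat L\cap A_j)\cup\{\xi_j\}$. It yields a regular function $p_1/q_1^e$ on $Y$, with $e\geq1$, which maps $L_j\cup\{\xi_j\}$ into $\Delta_j$ for each $j$.

Since $\supp T\subset J$, Remark \ref{guedj} provides a form $q_2$ with $\langle q_2\rangle\in\cT$ and no zero on $L$. After a small perturbation, $q_2$ does not vanish at any $\xi_j$ either. Set $p:=p_1q_2^n$ and $q:=q_1^eq_2^n$, with $n$ so large that $\langle q\rangle\in\cT$. All the required properties now hold, except perhaps smoothness and linear independence, and they are stable under small perturbations of $p$ and $q$. A generic small perturbation supplies the remaining two.
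\end{proof}

\begin{notation}\label{curve}
Since $J\subset N_\varepsilon(V)$, we can cover $J$ by finitely many balls of radius $\varepsilon$ centered on $V$. We add to the inequalities defining $\cT$ the requirement that the trace measure of the current have positive integral against a bump function in each of these balls. This gives a neighborhood $\cT'\subset\cT$ of $\langle q\rangle$, of the same type, with
\begin{equation}\label{dense}
J\subset N_{2\varepsilon}(\supp T')\quad\text{for all }T'\in\cT'.
\end{equation}

We also fix a smooth complete intersection curve
\[ C=\{q=Q_2=\dots=Q_{k-1}=0\} \]
which meets each $O_i$. If $k=2$, then $C=V$. In general, pick a point in each $V\cap O_i$, and take forms $Q_2,\dots,Q_{k-1}$ of large degree which vanish at these points and cut $V$ transversally there. Then perturb them using Bertini's theorem. Being a complete intersection of positive dimension, $C$ is connected.
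\end{notation}

\begin{lem}\label{jacobi}
For all large $M$, there is a form $s$ of degree $M$ whose divisor on $C$ is well placed.
\end{lem}

\begin{proof}
Let $g$ be the genus of $C$. By Jacobi inversion, the Abel--Jacobi image of $(C\cap O_1)^g$ has nonempty interior in the Jacobian of $C$. In a compact connected abelian group, the sum of sufficiently many copies of a nonempty open set is the whole group. So there is an integer $n_0$ such that every divisor of degree $n_0$ on $C$ is linearly equivalent to an effective divisor supported in $O_1$. (This is trivial if $g=0$.)

Choose points $c_i\in C\cap O_i$, and nonnegative integers $n_i=\theta_iM\deg C+O(1)$, $1\leq i\leq l$, with sum $M\deg C-n_0$. Let $H$ be a hyperplane section of $C$. Then $MH-\sum n_ic_i$ is linearly equivalent to an effective divisor $E$ of degree $n_0$ supported in $O_1$. Thus $E+\sum n_ic_i$ is the divisor of a section of $\mathcal{O}_C(M)$. For large $M$ this divisor is well placed, and by Serre's vanishing theorem the section is the restriction of a form of degree $M$.
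\end{proof}

\begin{prop}\label{forms}
There is an admissible tuple $R$ so that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for every $[b_0:b_1]\in\PP^1$, the form $b_1R_0-b_0R_1$ is nonzero and $\langle b_1R_0-b_0R_1\rangle\in\cT'$;
\item the common zeros of $R_0,\dots,R_{k-1}$, counted with multiplicity, form a well placed finite set;
\item $r$ has exactly $d$ attracting periodic points $\zeta_1,\dots,\zeta_d$, they are fixed, and $L_j\subset\cB_{\zeta_j}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be a large common multiple of the degrees of $q,Q_2,\dots,Q_{k-1}$. Let $m:=M/\deg q$, and take $s$ from Lemma \ref{jacobi}. For small $\eta\neq0$, set
\[ R_0:=pq^{m-1}+\eta s,\qquad R_1:=q^m,\qquad R_i:=Q_i^{M/\deg Q_i}\quad(2\leq i\leq k-1). \]
When $\eta=0$, we have
\[ \langle b_1R_0-b_0R_1\rangle=\Big(1-\frac1m\Big)\langle q\rangle+\frac1m\langle b_1p-b_0q\rangle. \]
For large $m$ this lies in $\cT'$ for all $[b_0:b_1]$. By compactness of $\PP^1$, (i) holds for small $\eta$. The forms $R_1,\dots,R_{k-1}$ cut out a multiple of $C$, and $R_0|_C=\eta s|_C$. So the common zeros of $R_0,\dots,R_{k-1}$ form a multiple of the divisor of $s$ on $C$, which gives (ii). Moreover $R_0/R_1=p/q+\eta s/q^m$, so for small $\eta$,
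\begin{equation}\label{intodiscs}
\text{$\rho$ is defined on $L_j\cup\{\xi_j\}$ and maps it into $\Delta_j$.}
\end{equation}

Conditions (i), (ii) and (\ref{intodiscs}) are stable under small perturbations of the forms. So we may assume that $B_2\cap H_1=\emptyset$, and then $\varphi:=\rho|_{H_1}$ is a rational map of degree $M$. Replacing $R_0$ by $R_0+\beta R_1$ translates the finite critical values of $\varphi$ by $\beta$. Since $\cJ(P)$ is a closed nowhere dense subset of $\C$, a suitable small $\beta$ puts all critical values of $\varphi$ in $\cF(P)$.

We now use the device of \cite{FHLT}. Under our identification of $H_1$ with $\Chat$, the point $\xi_j$ is $w_j$. By (\ref{intodiscs}), there is a disc $\Delta_j'\subset\Delta_j$ centered at $w_j$ with $\varphi(\Delta_j')\subset\Delta_j$. Take $n$ so large that $P^n(\overline{\Delta_j})\subset\Delta_j'$ for each $j$, and that $P^n$ maps all critical values of $\varphi$ into $\bigcup_j\Delta_j'$. Then $P^n\circ\varphi$ maps $\Delta_j'$ into a compact subset of itself, so it has an attracting fixed point $\zeta_j$ which attracts $\Delta_j'$. Its critical values are the $w_j$ and the images under $P^n$ of the critical values of $\varphi$, and all of these lie in $\bigcup_j\Delta_j'$. Every attracting cycle attracts a critical value. Hence $P^n\circ\varphi$ is hyperbolic, and $\zeta_1,\dots,\zeta_d$ are its only attracting periodic points.

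Write $P^n=[P_0:P_1]$, with $P_0,P_1$ coprime binary forms of degree $d^n$. Replace $(R_0,\dots,R_{k-1})$ by
\[ \big(P_0(R_0,R_1),\ P_1(R_0,R_1),\ R_2^{d^n},\dots,R_{k-1}^{d^n}\big). \]
Every member of the new pencil is a product of $d^n$ members of the old one, so (i) still holds. The common zeros are unchanged and all their multiplicities are multiplied by $d^{kn}$, so (ii) still holds. The new map $\rho$ is $P^n$ composed with the old one. It restricts to $P^n\circ\varphi$ on $H_1$ and maps $L_j$ into $\Delta_j'$. So (iii) holds, and so does condition (d) of Notation \ref{setup}.

Finally, add any form $R_k$ of the same degree. By Remark \ref{generic}, a generic small perturbation of the resulting tuple is admissible and still satisfies (i)--(iii).
\end{proof}

\noindent Theorems \ref{thmA} and \ref{thmB} are consequences of the next statement.

\begin{thm}\label{final}
Let $R$ be as in Proposition \ref{forms}. For all small $t>0$, the map $f_t$ is a Wada map with lakes $\cA_1,\dots,\cA_d$, and
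\[ L_j\subset\cA_j,\quad d_H(J,\cJ(f_t))<2\varepsilon,\quad d_H(S,\cJ_k(f_t))<2\varepsilon,\quad T_{f_t}\in\cT,\quad\mu_{f_t}\in\cM. \]
\end{thm}

\begin{proof}
By Proposition \ref{forms}(iii), we may take $\tau=1$ in Notation \ref{sinks}. Proposition \ref{wada} then shows that $f_t$ is a Wada map with lakes $\cA_j:=\cA_{\zeta_j}$, and (\ref{exhaust}) gives $L_j\subset\cA_j$. In particular, $\cJ(f_t)\subset\PP^k\setminus L=N_\varepsilon(J)$.

By Proposition \ref{forms}(i), the limit in (\ref{greenlimit}) belongs to $\cT'$. So $T_{f_t}\in\cT'\subset\cT$ for small $t$, and (\ref{dense}) gives $J\subset N_{2\varepsilon}(\cJ(f_t))$. The assertions about $\cJ_k(f_t)$ and $\mu_{f_t}$ follow from Proposition \ref{limits}, since $X_k$ is well placed.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Theorem \ref{thmB} follows from Theorem \ref{final} by letting $\varepsilon\rightarrow0$ while $\cT$ and $\cM$ shrink to $T$ and $\mu$.

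In Theorem \ref{thmA}, the implication $(3)\Rightarrow(2)$ is clear, and $(2)\Rightarrow(1)$ is in Remark \ref{guedj}. Assume (1), say $\{q_n=0\}\rightarrow J$. Any limit point $T$ of the currents $\langle q_n\rangle$ has mass one and is supported in $J$. Apply Theorem \ref{thmB} to this $T$, to $S=J$, and to any probability measure on $J$. Given $\varepsilon>0$, some finite subset of $A_j$ is $\varepsilon/2$-dense in $A_j$, so $A_j\subset N_{\varepsilon/2}(\cA_j^n)$ for large $n$. For large $n$ we also have $A_i\setminus N_{\varepsilon/2}(J)\subset\cA_i^n$ for every $i$. Since $J=\partial A_j$, it follows that
\[ \cA_j^n\subset A_j\cup N_{\varepsilon/2}(J)\subset N_{\varepsilon/2}(A_j). \]
Together with $\cJ(f_n)\rightarrow J$, this proves (3).
\end{proof}

\begin{rem}\label{wermer}
Fatou components are pseudoconvex \cite{Ue}, but condition (1) of Theorem \ref{thmA} cannot be replaced by pseudoconvexity of the $A_j$. We use a disc of a type introduced by Wermer (see \cite{DuS}). The disc
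\[ \Sigma:=\big\{\big(z,\ \bar z(1-|z|^2)e^{i|z|^2}\big):|z|\leq1\big\}\subset\C^2\subset\PP^2 \]
is totally real, and has the same boundary as $\Sigma_0:=\{(z,0):|z|\leq1\}$. Together they form a $2$-cycle in $\C^2$, which has intersection number zero with every algebraic curve. Intersections with $\Sigma_0$ count positively, so every algebraic curve which meets $\Sigma_0$ also meets $\Sigma$.

Let $\Omega$ be a smoothly bounded pseudoconvex neighborhood of $\Sigma$, so thin that $\partial\Omega$ contains a point $x\in\Sigma_0$. Fill a dense subset of $\PP^2\setminus\overline\Omega$ by open balls whose radii tend to zero and whose closures are disjoint from each other and from $\overline\Omega$. Let $J$ be the complement of the union of $\Omega$ and these balls. The balls accumulate at every point of $J$, and we can divide them into $d$ families each of which does so. Let $A_j$ be the union of the $j$th family, with $\Omega$ added to $A_1$.

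The $A_j$ are pseudoconvex and have common boundary $J$. If $J$ were a limit of curves, then as in the proof of Lemma \ref{runge} some curve would pass through $x$ and miss $\Sigma$. This is impossible, so $J$ is not a limit of Julia sets.
\end{rem}

\end{document}
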